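\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Alg}{\mathfrak A}
\newcommand{\Ker}{\mathcal K}
\newcommand{\Lin}{\mathcal L}
\newcommand{\En}{\mathcal E}
\newcommand{\Ind}{\mathcal I}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathrm E}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\tr}{\mathrm{tr}}
\renewcommand{\epsilon}{\varepsilon}

\title{Optimal-depth quantum sampling of spin systems\\ via spectral independence}
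\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The quantum sample of a distribution $\mu$ is the state $\sum_\sigma\sqrt{\mu(\sigma)}\,\ket\sigma$. We study whether the quantum sample of a spin system on an $n$-vertex graph of bounded degree can be produced as quickly as a classical sample, and we prove that under spectral independence it can. A circuit of depth $O(\log(n/\epsilon))$ and size $O(n\log(n/\epsilon))$, with all gates along edges of the graph, prepares it to within trace distance $\epsilon$. Depth $\Omega(\log n)$ is necessary for such circuits. To our knowledge, the earlier depth bounds were polynomial on general graphs and polylogarithmic on lattices. The result covers the hardcore and Ising models on all bounded-degree graphs up to the tree uniqueness threshold. We also show that an injective projected entangled pair state on any bounded-degree graph can be prepared by nearest-neighbor dissipation in time $O(\log(n/\epsilon))$, provided all partial sums of its parent Hamiltonian are gapped. Both results come from one construction. We split the graph into a bounded number of sparse classes, update each class on its own time scale, and build a Lyapunov operator for the resulting dynamics one class at a time.
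\end{abstract}

\section{Introduction}

Spectral independence, introduced in \cite{ALO20}, has become the standard route to sharp bounds on the cost of sampling from spin systems. On graphs of bounded degree it implies that the Glauber dynamics mixes in $O(n\log n)$ steps \cite{CLV21}, and that several chains that update many vertices at once mix in $O(\log n)$ rounds \cite{BCC22,BZ23}. The latter results rest on the \emph{$k$-partite factorization of entropy}, which reduces a global question about the system to questions about a few independent sets. Blanca and Zhang \cite{BZ23} sharpened this factorization by applying spectral independence anew at each scale of their analysis, and they used it to study the systematic scan. We apply the spectral gap that the factorization implies to a sampling problem from quantum computation.

A \emph{spin system} on a graph $G=(V,E)$ with spins $[q]=\{1,\dots,q\}$ is given by a nonnegative vertex weight $w_1$ and a nonnegative symmetric edge weight $w_2$. Its Gibbs distribution is
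\[
\mu(\sigma)\propto\prod_{v\in V}w_1(\sigma_v)\prod_{\{u,v\}\in E}w_2(\sigma_u,\sigma_v),\qquad\sigma\in[q]^V .
\]
The configurations in the support $\Omega$ of $\mu$ are called \emph{feasible}. A \emph{pinning} $\tau$ is the restriction of a feasible configuration to a set of vertices, and $\mu^\tau$ is $\mu$ conditioned on $\tau$. The influence matrix $\Psi^\tau$ is indexed by the pairs $(v,a)$ with $v$ unpinned and $\mu^\tau(\sigma_v=a)>0$. Its entries are
\[
\Psi^\tau\big((u,a),(v,a')\big)=\mu^\tau(\sigma_v=a'\mid\sigma_u=a)-\mu^\tau(\sigma_v=a')
\]
for $u\ne v$, and zero for $u=v$. Our hypotheses are those of \cite{BZ23}.

\begin{definition}\label{def:si}
The distribution $\mu$ is \emph{$\eta$-spectrally independent} if the largest eigenvalue of $\Psi^\tau$ is at most $\eta$ for every pinning $\tau$. It is \emph{$b$-marginally bounded} if every nonzero marginal $\mu^\tau(\sigma_v=a)$ is at least $b$. It is \emph{totally-connected} if the support of every $\mu^\tau$ is connected under changes of one spin.
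\end{definition}

The \emph{quantum sample}, or \emph{qsample}, of $\mu$ is the unit vector
\[
\ket\mu=\sum_{\sigma\in\Omega}\sqrt{\mu(\sigma)}\,\ket\sigma\ \in\ (\C^q)^{\otimes V}.
\]
Qsamples are the starting states of quantum walk algorithms and the examples of quantum learning theory. In physics they appear as ground states of Rokhsar--Kivelson Hamiltonians; see \cite{VWPC06}.

Measuring $\ket\mu$ gives a sample from $\mu$, but a classical sampler does not give $\ket\mu$. When the sampler is run in superposition, its output remains entangled with its random bits. Aharonov and Ta-Shma \cite{AT03} showed that a general way around this obstacle would place $\mathsf{SZK}$ in $\mathsf{BQP}$. Since their work it has been a basic question for which rapidly mixing systems a qsample is as cheap as a classical sample. We answer it, up to a constant factor, for all bounded-degree spin systems that satisfy Definition~\ref{def:si}.

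\subsection{Quantum sampling of Gibbs distributions}

A circuit is \emph{$G$-local} if each of its gates acts on one vertex or on the two endpoints of an edge; see Section~\ref{sec:circuits}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $q\ge2$, $\Delta\ge3$, $b>0$ and $\eta>0$. There is a constant $C=C(q,\Delta,b,\eta)$ with the following property. Let $\mu$ be a totally-connected, $b$-marginally bounded and $\eta$-spectrally independent Gibbs distribution on an $n$-vertex graph $G$ of maximum degree at most $\Delta$. Then there is a $G$-local circuit of depth at most $C$, with a register of dimension at most $C$ at each vertex, such that for every initial state supported on feasible configurations, the state $\rho_t$ after $t$ applications of the circuit satisfies
\begin{equation}\label{eq:main}
\big\|\rho_t-\ket\mu\bra\mu\big\|_{\tr}\le C\sqrt n\,e^{-t/C}.
\end{equation}
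In particular, from any feasible configuration, $\ket\mu$ is prepared to within trace distance $\epsilon$ in depth $O(\log(n/\epsilon))$ with $O(n\log(n/\epsilon))$ gates. The bound \eqref{eq:main} also holds for a time-independent Lindblad dynamics whose terms have bounded range and bounded norm.
\end{theorem}

\noindent
The depth is optimal among $G$-local circuits. Lemma~\ref{lem:lb} gives an $\Omega(\log n)$ lower bound for the high-temperature Ising model on every connected graph of bounded degree. Our circuit is simple to describe: it is determined by two greedy colorings and by the weights within bounded distance of each gate. On the other hand, the constant $C$ is very large, and the theorem is meant for fixed $\Delta$ only.

The usual way to prepare a qsample is quantum annealing \cite{AT03,SBBK08,WA08,HW20,Zha26}, which follows a sequence of states whose consecutive overlaps are bounded below. Such a sequence has length $\Omega(\sqrt n)$ even for independent spins, and its stages are carried out one after another. A recent version for bounded-degree commuting Hamiltonians uses $\tilde O(n^2)$ gates when the gap along the path is constant \cite{FLTZ26}. Ge, Moln\'ar and Cirac \cite{GMC16} obtained polylogarithmic depth on lattices of fixed dimension under a uniform gap assumption. Their method confines each step to a ball of polylogarithmic radius, and on an expander such a ball is the whole graph. In one dimension the optimal depth $\Theta(\log n)$ is known \cite{MSWC24}. Temme and Wocjan \cite{TW25} turn suitable coalescing couplings of Markov chains into channels that prepare qsamples, but spectral independence is not known to supply such a coupling. Theorem~\ref{thm:main} needs no annealing path, no coupling, and no bound on the growth of balls.

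Known bounds on spectral independence give the following corollary. We write the Ising model as $\mu(\sigma)\propto\exp(\beta\sum_{\{u,v\}\in E}\mathbf 1(\sigma_u=\sigma_v))$.

\begin{corollary}\label{cor:models}
Fix $\Delta\ge3$ and fix the parameters of one of the following models. On every $n$-vertex graph of maximum degree at most $\Delta$, its qsample can be prepared to within trace distance $\epsilon$ by a $G$-local circuit of depth $O(\log(n/\epsilon))$.
\begin{enumerate}
\item The hardcore model with fugacity $0<\lambda<\lambda_u(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$.
\item The Ising model with $|\beta|<\beta_u(\Delta)=\ln\frac{\Delta}{\Delta-2}$.
\item Uniform proper $q$-colorings with $q>11\Delta/6$.
\end{enumerate}
The same holds for the Ising model on boxes of $\mathbb Z^d$ for every $0<\beta<\beta_c(d)$.
\end{corollary}

\noindent
The threshold in the first item is sharp. For $\lambda>\lambda_u(\Delta)$, a polynomial-time algorithm that prepares the qsample would imply $\mathsf{NP}\subseteq\mathsf{BQP}$ \cite{Sly10,SS14}.

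Let us describe the proof. The state $\ket\mu$ is the ground state of a local Hamiltonian $H=\sum_vQ_v$, which is the negative of the generator of the Glauber dynamics written in an orthonormal basis. Our dynamics tests each term $Q_v$ weakly and applies a discrete derivative at $v$ when the test fails. The difficulty is that the terms do not commute, so a test at $v$ can raise the energy at its neighbors.

As in the $k$-partite approach of \cite{BCC22,BZ23}, we deal with one class of vertices at a time. Our classes consist of vertices at mutual distance at least $R$, and each class is updated much more slowly than the earlier ones. A class then sees the earlier classes in their ground space. The $k$-partite factorization, applied to the earlier classes with all other vertices pinned, gives a spectral gap, which shows that the interaction they transmit is small in operator norm (Lemma~\ref{lem:drift}). Since the gap holds with the same constant under every pinning, one value of $R$ serves all classes, and the number of classes is bounded.

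The ratios between the time scales do not depend on $n$, so the earlier classes typically carry a number of excitations proportional to $n$, and the state is far from their ground space. Lemma~\ref{lem:ext} handles this. It extends inequalities between local operators from that ground space to all states, with an error controlled by the energy.

Several ingredients are borrowed. The scan estimates in Section~\ref{sec:local} come from work on the detectability lemma \cite{AALV09,AAVL11,AAV16}. Derivatives serve as jump operators in \cite{LDCL25}, in a continuous setting. Weak measurements and gaps of all partial sums are used by Gily\'en and Sattath \cite{GS17} for the quantum local lemma. Confinement to a subspace by fast dissipation \cite{ZC14} and composite Lyapunov functions for two time scales \cite{KKO86} are familiar for systems of fixed size. What we add is a version of these arguments that is uniform in $n$ and in the geometry of the graph.

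\subsection{Injective tensor network states}

The same proof applies to projected entangled pair states (PEPS). Let $G$ have no isolated vertices. Place a maximally entangled state $\omega_e\in\C^\chi\otimes\C^\chi$ on each edge $e$, with one factor at each endpoint. For each vertex $x$, let $A_x$ be an invertible operator on the factors at $x$. The \emph{injective PEPS} defined by these data is
\[
\ket\psi\propto\Big(\bigotimes_{x\in V}A_x\Big)\bigotimes_{e\in E}\ket{\omega_e}.
\]
For $e=\{x,y\}$, let $Q_e$ be the orthogonal projection whose kernel consists of the vectors $A_xA_y(\omega_e\otimes f)$. The \emph{parent Hamiltonian} of $\ket\psi$ is $\sum_eQ_e$.

\begin{theorem}\label{thm:peps}
Let $\Delta\ge3$, $\kappa\ge1$ and $\alpha>0$. Suppose that $G$ has $n$ vertices and maximum degree at most $\Delta$, and that $\|A_x\|\|A_x^{-1}\|\le\kappa$ for all $x$. Suppose also that for every $S\subseteq E$, the nonzero eigenvalues of $\sum_{e\in S}Q_e$ are at least $\alpha$. Then there is a time-independent nearest-neighbor Lindblad dynamics, with terms of bounded norm, such that from every initial state
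\[
\big\|\rho_t-\ket\psi\bra\psi\big\|_{\tr}\le C\sqrt n\,e^{-t/C},\qquad C=C(\Delta,\kappa,\alpha).
\]
Moreover, a $G$-local circuit of depth $O(\log(n/\epsilon))$ prepares $\ket\psi$ to within trace distance $\epsilon$.
\end{theorem}

\noindent
Dissipative preparation of these states was proposed in \cite{KBD08,VWC09}, where convergence is proved without a general polynomial bound on its time. Polynomial-time preparation \cite{STV12}, and polylogarithmic depth on lattices \cite{GMC16}, are known under a different hypothesis, namely a gap for the states in which only some of the $A_x$ have been applied. We claim no novelty for chains, or for operators $A_x$ close to unitary, where perturbative arguments are available.

\section{Preliminaries}

We first fix our conventions for quantum dynamics. We then introduce a setting that contains both of our applications.

\subsection{Quantum circuits and Lindblad dynamics}\label{sec:circuits}

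In a $G$-local circuit each vertex holds a register, which may include ancillas. A layer applies arbitrary channels to disjoint vertices and edges of $G$, and the depth is the number of layers. In Theorem~\ref{thm:main} the only nonunitary operations are resets of ancillas, so the circuit can be made unitary by supplying fresh ones. We do not restrict the gates to a finite set.

All Hilbert spaces are finite-dimensional. For Hermitian operators, $X\le Y$ means that $Y-X$ is positive semidefinite. We write $\av Y=\tr(\rho Y)$ when the state $\rho$ is clear, and $\|\cdot\|_{\tr}$ for half the trace norm. For a unit vector $\psi$,
\begin{equation}\label{eq:fid}
\big\|\rho-\ket\psi\bra\psi\big\|_{\tr}\le\sqrt{1-\bra\psi\rho\ket\psi}.
\end{equation}

We let dynamics act on observables. Let $(K_{v,a})_a$ be a finite family of \emph{jump operators} with $h_v:=\sum_aK_{v,a}^*K_{v,a}\le I$. Its Lindblad generator acts on a Hermitian operator $Y$ by
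\begin{equation}\label{eq:lind}
\Lin_v(Y)=\sum_aK_{v,a}^*YK_{v,a}-\frac{h_vY+Yh_v}{2}
=\frac12\sum_a\Big(K_{v,a}^*[Y,K_{v,a}]+[Y,K_{v,a}]^*K_{v,a}\Big).
\end{equation}
A nonnegative combination $\Lin$ of such generators defines an evolution of states with $\frac{d}{dt}\av Y=\av{\Lin(Y)}$. For $s\in[0,1]$, the corresponding discrete update is the channel
\begin{equation}\label{eq:update}
\Phi_{v,s}(Y)=s\sum_aK_{v,a}^*YK_{v,a}+(I-sh_v)^{1/2}\,Y\,(I-sh_v)^{1/2}
=Y+s\Lin_v(Y)+O(s^2\|Y\|).
\end{equation}

\subsection{Local systems and the $k$-partite scan}\label{sec:local}

\begin{definition}[Local system]
Let $D\ge2$. A \emph{local system of degree $D$} consists of a Hilbert space, a graph $\Gamma$ of maximum degree at most $D$ on a finite set $\Ind$, and, for each $v\in\Ind$, a unital $*$-algebra of operators $\Alg_v$ and an orthogonal projection $Q_v\in\Alg_v$. We require $\Alg_u$ and $\Alg_v$ to commute whenever $u$ and $v$ are distinct and not adjacent.
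\end{definition}

We write $B_\ell(v)$ for the ball of radius $\ell$ in $\Gamma$. For $S\subseteq\Ind$, let $\Alg_S$ be the algebra generated by the $\Alg_v$ with $v\in S$. Let $H_S=\sum_{v\in S}Q_v$, let $\Ker_S$ be its kernel, and let $\Pi_S$ be the orthogonal projection onto $\Ker_S$. We abbreviate $H=H_\Ind$ and $\Lambda+u=\Lambda\cup\{u\}$.

\begin{definition}\label{def:hyp}
Let $\alpha\in(0,1]$. A local system is \emph{$\alpha$-gapped} if $H_S\ge\alpha(I-\Pi_S)$ for every $S\subseteq\Ind$. It has \emph{$\alpha$-annihilators} if for every $\Lambda\subseteq\Ind$ and $u\notin\Lambda$ there are finitely many operators $K_a\in\Alg_u$, with $\sum_aK_a^*K_a\le I$, such that:
\begin{enumerate}
\item[(A1)] each $K_a$ vanishes on $\Ker_{(\Lambda+u)\cap B_1(u)}$;
\item[(A2)] each $K_a$ maps $\Ker_\Lambda$ into $\Ker_{\Lambda+u}$;
\item[(A3)] $\sum_a\|K_ag\|^2\ge\alpha\|Q_ug\|^2$ for all $g\in\Ker_\Lambda$.
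\end{enumerate}
\end{definition}

\noindent
Informally, an annihilator removes an excitation at $u$ without creating one in $\Lambda$. We will use the following form of the detectability lemma.

\begin{lemma}[\cite{AAV16}]\label{lem:dl}
Let $Q_1,\dots,Q_N$ be orthogonal projections, each commuting with all but at most $D$ of the others. If $f'=(I-Q_N)\cdots(I-Q_1)f$, then $\sum_j\|Q_jf'\|^2\le D^2(\|f\|^2-\|f'\|^2)$.
\end{lemma}

Partition $\Ind$ into $k=D+1$ independent sets $\Ind_1,\dots,\Ind_k$ of $\Gamma$. For $\Lambda\subseteq\Ind$, the \emph{symmetrized $k$-partite scan} of $\Lambda$ is
\[
T_\Lambda=P^*P,\qquad P=\Pi_{\Lambda\cap\Ind_k}\cdots\Pi_{\Lambda\cap\Ind_1}.
\]
Each layer $\Pi_{\Lambda\cap\Ind_j}$ is a product of commuting projections $I-Q_v$.

\begin{lemma}\label{lem:scan}
Consider an $\alpha$-gapped local system of degree $D$, and put $\theta=(1+\alpha/D^2)^{-1}$. For all $\Lambda\subseteq\Ind$ and $m\ge1$ the following hold.
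\begin{enumerate}[(a)]
\item $\Pi_\Lambda\le T_\Lambda^m\le\Pi_\Lambda+\theta^m(I-\Pi_\Lambda)$.
\item $\av{T_\Lambda^mf,H_\Lambda T_\Lambda^mf}\le D^2\theta^m\|(I-\Pi_\Lambda)f\|^2$ for every vector $f$.
\item If $g\in\Ker_\Lambda$, $O\in\Alg_u$, $O'\in\Alg_w$ and $\mathrm{dist}_\Gamma(u,w)\ge2km+2$, then $\av{O'g,T_\Lambda^mOg}=\av{O'g,Og}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $P$ and $P^*$ fix $\Ker_\Lambda$ pointwise, so they preserve its orthogonal complement. For $f\perp\Ker_\Lambda$, the gap and Lemma~\ref{lem:dl} give $\alpha\|Pf\|^2\le D^2(\|f\|^2-\|Pf\|^2)$. Thus $\|Pf\|^2\le\theta\|f\|^2$, which proves (a). In (b) we may assume $f\perp\Ker_\Lambda$. Lemma~\ref{lem:dl}, applied to $P^*$, bounds the left side by $D^2\|PT_\Lambda^{m-1}f\|^2\le D^2\theta^{2m-1}\|f\|^2$.

For (c), apply the $2km$ layers of $T_\Lambda^m$ to $Og$ in turn. In the $j$-th layer, a factor $I-Q_v$ with $v\notin B_j(u)$ commutes with $\Alg_{B_{j-1}(u)}$ and fixes $g$. By induction on $j$, all such factors may be deleted. The remaining factors have $v\in B_{2km}(u)$. They commute with $O'$ and therefore fix $O'g$, so they may be deleted from the inner product as well.
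\end{proof}

\section{Dissipative dynamics for local systems}\label{sec:general}

In this section we prove a general result from which Theorems~\ref{thm:main} and~\ref{thm:peps} will follow. We fix a local system of degree $D$ that is $\alpha$-gapped and has $\alpha$-annihilators. A \emph{constant} is a positive number that depends only on $D$ and $\alpha$.

We begin by defining the dynamics. Choose a constant integer $m_0\ge1$ with
\begin{equation}\label{eq:m0}
\theta^{m_0}\cdot\frac D\alpha\le\frac{\alpha^2}{2},\qquad\text{and put}\qquad R=2km_0+2,\qquad p=D^R.
\end{equation}
A greedy coloring partitions $\Ind$ into classes $U_1,\dots,U_p$, some possibly empty, in which distinct vertices are at distance at least $R$. Let $\Lambda_i=U_1\cup\dots\cup U_i$, with $\Lambda_0=\emptyset$. For $v\in U_i$, let $(K_{v,a})_a$ be the annihilators of the pair $(\Lambda_{i-1},v)$. Given rates $\gamma_1,\dots,\gamma_p\in(0,1]$, write $\gamma(v)=\gamma_i$ for $v\in U_i$, and set
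\[
\Lin^{(i)}=\sum_{v\in\Lambda_i}\gamma(v)\Lin_v,\qquad\Lin=\Lin^{(p)}.
\]
The discrete version $\Phi_s$ is a systematic scan. It is the composition of $k$ layers, the $j$-th of which consists of the commuting updates $\Phi_{v,s\gamma(v)}$ with $v\in\Ind_j$.

\begin{theorem}\label{thm:general}
There are constants $\gamma_1,\dots,\gamma_p,s\in(0,1]$ and $C$ such that
\[
e^{t\Lin}(H)\le Ce^{-t/C}H\quad(t\ge0)\qquad\text{and}\qquad\Phi_s^t(H)\le Ce^{-t/C}H\quad(t=0,1,2,\dots).
\]
\end{theorem}

Section~\ref{sec:forms} introduces the class of operators that we work with. The proof of the theorem occupies Sections~\ref{sec:pfgeneral}--\ref{sec:pflemmas}.

\subsection{Local forms}\label{sec:forms}

\begin{definition}
Let $W\subseteq\Ind$ and let $L\ge1$ be an integer. A \emph{$W$-form of complexity $L$} is an operator $Y=\sum_{x\in\Ind}Y_x$ in which each $Y_x\in\Alg_{B_L(x)}$ is Hermitian, has norm at most $L$, and vanishes on $\Ker_{W\cap B_L(x)}$.
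\end{definition}

\noindent
For example, $H_W$ is a $W$-form of complexity $1$. A form remains one if $W$ or $L$ is enlarged. A real linear combination of $W$-forms is a $W$-form, with complexity bounded in terms of the coefficients and the complexities of the summands. Note also that by (A1),
\begin{equation}\label{eq:kill}
K_{v,a}\text{ vanishes on }\Ker_{\Lambda_i\cap B_1(v)}\qquad\text{for all }v\in\Lambda_i .
\end{equation}

\begin{lemma}\label{lem:forms}
Let $W=\Lambda_i$ for some $i$, and let $Y$ be a $W$-form of complexity $L$. For $S\subseteq W$ and numbers $c_v\in[0,1]$, put
\[
\mathcal G=\sum_{v\in S}c_v\Lin_v,\qquad Z=\sum_{v\in S}c_v\sum_a[Y,K_{v,a}]^*[Y,K_{v,a}].
\]
With $C_0=(D+1)/\alpha$ and some $L'=L'(L,D,\alpha)$, the following hold.
\begin{enumerate}[(a)]
\item $-L'H_W\le Y\le L'H_W$.
\item $\mathcal G(Y)$ and $Z$ are $W$-forms of complexity $L'$.
\item If $S=\Lambda_j$ with $j\le i$, then $\sum_{v\in S}c_vh_v\le C_0H_S$, and in every state $|\av{\mathcal G(Y)}|\le\sqrt{C_0\av{H_S}\av Z}$.
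\item If $J\subseteq W$ is an independent set, there is a $W$-form $Y'$ of complexity $L+1$ such that $Y'g=\Pi_JYg$ for all $g\in\Ker_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\pm Y_x\le L(I-\Pi_{W\cap B_L(x)})\le(L/\alpha)H_{W\cap B_L(x)}$. Sum over $x$.

(b) The operator $\Lin_v(Y_x)$ is zero unless $v\in B_{L+1}(x)$. In that case it lies in $\Alg_{B_{L+1}(x)}$, has norm at most $2L$, and by \eqref{eq:kill} vanishes on $\Ker_{W\cap B_{L+2}(x)}$. For $Z$, note that $[Y,K_{v,a}]=[\tilde Y,K_{v,a}]$ with $\tilde Y=\sum_{x\in B_{L+1}(v)}Y_x$. Hence the term of $Z$ indexed by $v$ lies in $\Alg_{B_{2L+1}(v)}$, has norm at most $4\|\tilde Y\|^2$, and vanishes on $\Ker_{W\cap B_{2L+1}(v)}$.

(c) By \eqref{eq:kill}, $h_v\le I-\Pi_{S\cap B_1(v)}\le\alpha^{-1}H_{S\cap B_1(v)}$ for $v\in S$, which gives the first bound. The second follows from the first and the Cauchy--Schwarz inequality, applied to the last expression in \eqref{eq:lind}.

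(d) Let $\mathcal M_v(O)=Q_vOQ_v+(I-Q_v)O(I-Q_v)$. This map does not increase norms, and $\mathcal M_v(O)g=(I-Q_v)Og$ whenever $Q_vg=0$. The maps $\mathcal M_v$ with $v\in J$ commute. Let $\mathcal M$ be their product and put $Y'=\mathcal M(Y)$, so that $Y'g=\Pi_JYg$ on $\Ker_J$. The maps with $v\notin B_{L+1}(x)$ fix $Y_x$. Therefore $\mathcal M(Y_x)$ lies in $\Alg_{B_{L+1}(x)}$ and vanishes on $\Ker_{W\cap B_{L+1}(x)}$.
\end{proof}

\subsection{Proof of main result for local systems: Theorem~\ref{thm:general}}\label{sec:pfgeneral}

The energy $\av H$ need not decrease along the dynamics. Our main technical result provides a comparable local form that does.

\begin{theorem}\label{thm:lyap}
There are constants $\gamma_1,\dots,\gamma_p\in(0,1]$ and $L_0,\dots,L_p$ such that for each $0\le i\le p$ there is a $\Lambda_i$-form $X_i$ of complexity $L_i$ with
\begin{equation}\label{eq:lyap}
X_i\ge H_{\Lambda_i}\qquad\text{and}\qquad\Lin^{(i)}(X_i)\le-H_{\Lambda_i}.
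\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $X=X_p=\sum_xX_x$ and $L=L_p$. By Lemma~\ref{lem:forms}(a), $H\le X\le C'H$ for a constant $C'\ge1$. Hence $\Lin(X)\le-X/C'$, and since $e^{t\Lin}$ preserves order,
\[
e^{t\Lin}(H)\le e^{t\Lin}(X)\le e^{-t/C'}X\le C'e^{-t/C'}H .
\]

We turn to the scan. Each layer enlarges the support of an operator by distance at most one, so only the updates at vertices of $B_{L+k}(x)$ affect $X_x$. There are boundedly many of these. By \eqref{eq:update}, the operator
\[
\Phi_s(X_x)-X_x-s\Lin(X_x)\in\Alg_{B_{L+k}(x)}
\]
therefore has norm at most a constant times $s^2$. If $Og=0$ and $K_{v,a}g=0$ for all $a$, then $\Lin_v(O)g=0$ and $\Phi_{v,s'}(O)g=0$ for every $s'$. So the displayed operator vanishes on $\Ker_{B_{L+k+1}(x)}$. It follows that $s^{-2}(\Phi_s(X)-X-s\Lin(X))$ is an $\Ind$-form of constant complexity, and Lemma~\ref{lem:forms}(a) gives
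\[
\Phi_s(X)\le X-sH+C''s^2H
\]
for a constant $C''\ge1$. With $s=1/(2C'')$ we obtain $\Phi_s(X)\le(1-s/(2C'))X$. Iterating this inequality completes the proof.
\end{proof}

\subsection{Proof of the main technical theorem: Theorem~\ref{thm:lyap}}\label{sec:pflyap}

We use induction on $i$, starting from $X_0=0$. Suppose that $\gamma_1,\dots,\gamma_{i-1}$ and $X_{i-1}$ have been found. For the rest of Section~\ref{sec:general} we write
\[
\Lambda=\Lambda_{i-1},\qquad U=U_i,\qquad W=\Lambda\cup U,\qquad X=X_{i-1},\qquad\Pi=\Pi_\Lambda,\qquad T=T_\Lambda,
\]
\[
\mathcal A=\Lin^{(i-1)},\qquad\mathcal B=\sum_{u\in U}\Lin_u,\qquad F=\sum_{u\in U}h_u .
\]
Thus $\Lin^{(i)}=\mathcal A+\gamma_i\mathcal B$, and $F$ is a $W$-form of complexity $1$. By (A1) and the gap, $h_u\le\alpha^{-1}H_{\Lambda+u}$. Together with (A3) this gives
\begin{equation}\label{eq:FH}
\alpha\av{g,H_Wg}\le\av{g,Fg}\le\alpha^{-1}\av{g,H_Wg}\qquad(g\in\Ker_\Lambda).
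\end{equation}

We need two lemmas, both proved in Section~\ref{sec:pflemmas}. The first says that the updates in $U$ would decrease $F$ if the state were confined to $\Ker_\Lambda$. Its constants do not depend on $i$.

\begin{lemma}\label{lem:drift}
For every $g\in\Ker_\Lambda$,
\begin{align}
\|(I-\Pi)Fg\|^2&\le\frac D\alpha\av{g,Fg},\label{eq:leak}\\
\sum_{u\in U}\sum_a\av{K_{u,a}g,FK_{u,a}g}-\|\Pi Fg\|^2&\le-\frac{\alpha^2}{2}\av{g,Fg}.\label{eq:drift}
\end{align}
\end{lemma}

\noindent
The second lemma removes the confinement. For a state, put $\En_\Lambda=\av{H_\Lambda}$ and $\En_W=\av{H_W}$. Note that $\En_\Lambda\le\En_W$.

\begin{lemma}\label{lem:ext}
Let $Y$ be a $W$-form of complexity $L$ with $\av{g,Yg}\le0$ for all $g\in\Ker_\Lambda$. Then in every state
\[
\av Y\le C\sqrt{\En_\Lambda\En_W},
\]
where $C$ depends only on $D$, $\alpha$, $L_{i-1}$ and $L$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lyap}]
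Let $m\ge1$ be an integer to be chosen below. We apply Lemma~\ref{lem:forms}(d) to $F$ once for each layer of $T^m$. This yields a $W$-form $Y$ of complexity $2km+1$ with
\[
Yg=T^mFg\qquad(g\in\Ker_\Lambda).
\]
Let $Z=\sum_{v\in\Lambda}\gamma(v)\sum_a[Y,K_{v,a}]^*[Y,K_{v,a}]$, and put
\[
c=\alpha^3/2,\qquad\zeta=C_0D^3\alpha^{-2}\theta^m .
\]
We claim that for all $g\in\Ker_\Lambda$,
\begin{align}
\av{g,\mathcal B(X)g}&=0,\label{eq:c1}\\
\av{g,Yg}&\ge\alpha\av{g,H_Wg},\label{eq:c2}\\
\av{g,\mathcal B(Y)g}&\le-c\av{g,H_Wg},\label{eq:c3}\\
\av{g,Zg}&\le\zeta\av{g,H_Wg}.\label{eq:c4}
\end{align}
By (A2), $K_{u,a}g\in\Ker_\Lambda$ for $u\in U$. Since $X$ vanishes on $\Ker_\Lambda$, this gives \eqref{eq:c1}. Since $T$ is Hermitian and fixes $\Ker_\Lambda$, the quadratic forms of $Y$ and $F$ agree on $\Ker_\Lambda$, and \eqref{eq:c2} follows from \eqref{eq:FH}. For the same reason,
\[
\av{g,\mathcal B(Y)g}=\sum_{u\in U}\sum_a\av{K_{u,a}g,FK_{u,a}g}-\av{Fg,T^mFg}.
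\]
Now \eqref{eq:c3} follows from $T^m\ge\Pi$, \eqref{eq:drift} and \eqref{eq:FH}. Finally, for $v\in\Lambda$ we have $K_{v,a}g=0$, so $[Y,K_{v,a}]g=-K_{v,a}T^mFg$. Lemmas~\ref{lem:forms}(c) and~\ref{lem:scan}(b) give
\[
\av{g,Zg}\le C_0\av{T^mFg,H_\Lambda T^mFg}\le C_0D^2\theta^m\|(I-\Pi)Fg\|^2,
\]
and \eqref{eq:c4} follows from \eqref{eq:leak} and \eqref{eq:FH}.

By Lemma~\ref{lem:forms}(b), the operators $\mathcal B(X)$, $\alpha H_W-Y$, $\mathcal B(Y)+cH_W$ and $Z-\zeta H_W$ are $W$-forms. We apply Lemma~\ref{lem:ext} to each of them. In every state,
\begin{equation}\label{eq:all}
\begin{aligned}
\av{\mathcal B(X)}&\le C_1\sqrt{\En_\Lambda\En_W},&\qquad
\av Y&\ge\alpha\En_W-C_2\sqrt{\En_\Lambda\En_W},\\
\av{\mathcal B(Y)}&\le-c\,\En_W+C_2\sqrt{\En_\Lambda\En_W},&\qquad
\av Z&\le\zeta\En_W+C_2\sqrt{\En_\Lambda\En_W}.
\end{aligned}
\end{equation}
Here $C_2$ depends on $D,\alpha,L_{i-1}$ and $m$, whereas $C_1$ depends only on $D,\alpha$ and $L_{i-1}$. The last bound implies $\av Z\le2\zeta\En_W+C_2^2\En_\Lambda/(4\zeta)$. By Lemma~\ref{lem:forms}(c),
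\begin{equation}\label{eq:AY}
\av{\mathcal A(Y)}\le\sqrt{2C_0\zeta}\,\sqrt{\En_\Lambda\En_W}+C_3\En_\Lambda,\qquad C_3:=C_2\sqrt{C_0/(4\zeta)}.
\end{equation}

For $\delta,M>0$, set $X'=Y+MX$ and $\gamma_i=\delta/M$. The induction hypothesis gives $\av{\mathcal A(X)}\le-\En_\Lambda$. Together with \eqref{eq:all} and \eqref{eq:AY}, this yields
\begin{equation}\label{eq:total}
\av{\Lin^{(i)}(X')}\le-(M-C_3)\En_\Lambda-\gamma_ic\,\En_W+\Big(\delta C_1+\sqrt{2C_0\zeta}+\gamma_iC_2\Big)\sqrt{\En_\Lambda\En_W}.
\end{equation}
Write $\xi=\sqrt{\delta c/2}$. We choose the parameters in the following order.
\begin{enumerate}
\item Choose $\delta$ so small that $\delta C_1\le\xi/3$. This does not involve $m$.
\item Choose $m$ so large that $\sqrt{2C_0\zeta}\le\xi/3$. This fixes $C_2$ and $C_3$.
\item Choose $M\ge\max\{\delta,\,2C_3,\,C_2^2/(2\alpha)\}$ so large that $\gamma_iC_2\le\xi/3$.
\end{enumerate}
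All three are constants. By the arithmetic--geometric mean inequality,
\[
\xi\sqrt{\En_\Lambda\En_W}\le\frac M4\En_\Lambda+\frac{\gamma_ic}{2}\En_W .
\]
So \eqref{eq:total} gives $\Lin^{(i)}(X')\le-(\gamma_ic/2)H_W$. Since $X\ge H_\Lambda$, we also have
\[
\av{X'}\ge\alpha\En_W-C_2\sqrt{\En_\Lambda\En_W}+M\En_\Lambda\ge\frac\alpha2\En_W\ge\frac{\gamma_ic}{2}\En_W .
\]
Therefore $X_i=2X'/(\gamma_ic)$ satisfies \eqref{eq:lyap}, and it is a $W$-form of constant complexity.
\end{proof}

\subsection{Drift and extension: Proofs of Lemmas~\ref{lem:drift} and~\ref{lem:ext}}\label{sec:pflemmas}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
Let $v\in\Lambda$ and $u\in U$. If they are not adjacent, then $Q_vh_ug=h_uQ_vg=0$. Since $R\ge3$, each $v$ has at most one neighbor in $U$. Using the gap and $h_u^2\le h_u$, we obtain
\[
\alpha\|(I-\Pi)Fg\|^2\le\sum_{v\in\Lambda}\|Q_vFg\|^2\le D\sum_{u\in U}\|h_ug\|^2\le D\av{g,Fg}.
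\]
This is \eqref{eq:leak}.

Next we show that for each $u\in U$,
\begin{equation}\label{eq:diag}
\|\Pi h_ug\|^2\ge\alpha^2\av{g,h_ug}.
\end{equation}
Let $g'=g-\Pi_{\Lambda+u}g$. Then $g'\in\Ker_\Lambda$, and $h_ug'=h_ug$ by (A1). By (A3) and the gap of $H_{\Lambda+u}$,
\[
\av{g,h_ug}=\av{g',h_ug'}\ge\alpha\av{g',H_{\Lambda+u}g'}\ge\alpha^2\|g'\|^2 .
\]
On the other hand, $\av{g,h_ug}=\av{g',\Pi h_ug}\le\|g'\|\,\|\Pi h_ug\|$. These two bounds imply \eqref{eq:diag}.

By Lemma~\ref{lem:scan}(a), \eqref{eq:leak} and \eqref{eq:m0},
\[
\|\Pi Fg\|^2\ge\av{Fg,T^{m_0}Fg}-\frac{\alpha^2}{2}\av{g,Fg}.
\]
Expand $\av{Fg,T^{m_0}Fg}$ as a sum over pairs $u,w\in U$. For $u\ne w$, Lemma~\ref{lem:scan}(c) and the choice of $R$ give $\av{h_wg,T^{m_0}h_ug}=\av{h_wg,h_ug}$. For $u=w$ we use $T^{m_0}\ge\Pi$ and \eqref{eq:diag}. Hence
\begin{equation}\label{eq:proj}
\|\Pi Fg\|^2\ge\sum_{u\ne w}\av{h_wg,h_ug}+\frac{\alpha^2}{2}\av{g,Fg}.
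\end{equation}
Finally, $h_uK_{u,a}g=0$ by (A2) and (A1), and $h_w$ commutes with $\Alg_u$ for $w\in U\setminus\{u\}$. Therefore
\[
\sum_{u\in U}\sum_a\av{K_{u,a}g,FK_{u,a}g}=\sum_{u\ne w}\av{h_wg,h_ug}.
\]
Subtracting \eqref{eq:proj} gives \eqref{eq:drift}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ext}]
Let $\rho_t$ be the evolution of the given state under $\mathcal A$ alone, and let $\av\cdot_t$, $\En_\Lambda(t)$ and $\En_W(t)$ refer to $\rho_t$. In this proof $C$ denotes quantities that depend only on $D,\alpha,L_{i-1}$ and $L$, and that may change from line to line.

The induction hypothesis and Lemma~\ref{lem:forms}(a) give $H_\Lambda\le X\le CH_\Lambda$ and $\mathcal A(X)\le-H_\Lambda$. Hence
\begin{equation}\label{eq:decay}
\En_\Lambda(t)\le Ce^{-t/C}\En_\Lambda(0),\qquad\text{and so}\qquad\int_0^\infty\sqrt{\En_\Lambda(t)}\,dt\le C\sqrt{\En_\Lambda(0)}.
\end{equation}
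Let $Y'$ be either $Y$ or $H_W$. Apply Lemma~\ref{lem:forms}(c) to $Y'$ with $S=\Lambda$. The operator $Z$ that appears there is at most $CH_W$, by parts (b) and (a) of the same lemma. Thus
\begin{equation}\label{eq:speed}
\Big|\frac{d}{dt}\av{Y'}_t\Big|\le C\sqrt{\En_\Lambda(t)\En_W(t)}.
\end{equation}
Take $Y'=H_W$ first. For every $\epsilon>0$, the derivative of $\sqrt{\En_W(t)+\epsilon}$ is at most $C\sqrt{\En_\Lambda(t)}$. Integrating and letting $\epsilon\to0$, we find
\[
\sqrt{\En_W(t)}\le\sqrt{\En_W(0)}+C\sqrt{\En_\Lambda(0)}\le(C+1)\sqrt{\En_W(0)}.
\]
Now take $Y'=Y$ in \eqref{eq:speed} and integrate again. For all $t\ge0$,
\[
\av Y_0\le\av Y_t+C\sqrt{\En_\Lambda(0)\En_W(0)}.
\]
By compactness, $\rho_t$ converges along some sequence $t\to\infty$. By \eqref{eq:decay} the limit is supported on $\Ker_\Lambda$, so the expectation of $Y$ in it is at most zero. The lemma follows.
\end{proof}

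\section{Spin systems on general graphs}\label{sec:spin}

We now derive Theorem~\ref{thm:main} from Theorem~\ref{thm:general}. We also prove the following lower bound. Bounds of this kind are known for matrix product states \cite{MSWC24} and for classical distributed sampling \cite{FSY17}.

\begin{lemma}\label{lem:lb}
Fix $\Delta\ge3$ and $0<\beta<\beta_u(\Delta)$. Let $\mu$ be the Ising distribution on a connected $n$-vertex graph $G$ of maximum degree at most $\Delta$. Every $G$-local circuit that maps a product state to within trace distance $1/2$ of $\ket\mu$ has depth $\Omega(\log n)$.
\end{lemma}

\subsection{Proof of main result for spin systems: Theorem~\ref{thm:main}}

Let $\C^\Omega$ be the span of the feasible configurations. We identify it with $L^2(\mu)$ through the unitary map $g\mapsto\sum_\sigma g(\sigma)\sqrt{\mu(\sigma)}\ket\sigma$. The constant function $1$ corresponds to $\ket\mu$. Let
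\[
Q_vg=g-\E_\mu[g\mid\sigma_{V\setminus\{v\}}],
\]
so that $I-Q_v$ is the heat-bath update at $v$. Spectral independence enters the proof only through the following factorization.

\begin{theorem}[{\cite{BCC22}; \cite[Theorem 3.3]{BZ23}}]\label{thm:kpf}
Let $\nu$ be the Gibbs distribution of a spin system, possibly with a boundary condition, on a graph of maximum degree at most $\Delta$. Suppose that $\nu$ is totally-connected, $b$-marginally bounded and $\eta$-spectrally independent. There is $C_{\mathrm{KPF}}=C_{\mathrm{KPF}}(\Delta,b,\eta)\ge1$ such that for every partition of the vertices into independent sets $V_1,\dots,V_{\Delta+1}$ and every $f\ge0$,
\[
\Ent_\nu(f)\le C_{\mathrm{KPF}}\sum_j\E_\nu\big[\Ent_{V_j}(f)\big].
\]
Here $\Ent_\nu(f)=\E_\nu[f\log(f/\E_\nu f)]$, and $\Ent_{V_j}$ is the same functional for $\nu$ conditioned on the spins outside $V_j$.
\end{theorem}

\begin{corollary}\label{cor:gap}
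Under the hypotheses of Theorem~\ref{thm:main}, for every $S\subseteq V$ we have $\Pi_Sg=\E_\mu[g\mid\sigma_{V\setminus S}]$ and $H_S\ge C_{\mathrm{KPF}}^{-1}(I-\Pi_S)$.
\end{corollary}

\begin{proof}
The hypotheses pass to $\mu^\tau$ for every pinning $\tau$ of $V\setminus S$. Apply Theorem~\ref{thm:kpf} to $\mu^\tau$ and $f=1+\epsilon g$ with $g$ real, and let $\epsilon\to0$. This gives the same inequality with variances in place of entropies. The spins in an independent set are conditionally independent, so the Efron--Stein inequality bounds each variance on the right by a sum of single-site variances. Averaging over $\tau$ gives
\[
\big\|g-\E_\mu[g\mid\sigma_{V\setminus S}]\big\|^2\le C_{\mathrm{KPF}}\av{g,H_Sg}.
\]
This extends to complex $g$ by taking real and imaginary parts. Since $H_S$ vanishes on functions of $\sigma_{V\setminus S}$, both assertions follow.
\end{proof}

Without hard constraints, the annihilators at $u$ could be taken to be the discrete derivatives in $\sigma_u$. In general, a change of $\sigma_u$ may force changes nearby. The next claim shows that a bounded neighborhood suffices for this. Given $r\ge1$, $\Lambda\subseteq V$ and $u\notin\Lambda$, define
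\[
N=\{v\in\Lambda+u:\mathrm{dist}_G(u,v)\le r\}.
\]
For $\sigma\in\Omega$, let $\mathcal S(\sigma)$ be the set of spins that have positive probability at $u$ when $V\setminus N$ is pinned to $\sigma_{V\setminus N}$.

\begin{claim}\label{claim:local}
There is $r=r(\Delta,b,\eta)$ such that, for all $\Lambda$ and $u$, the set $\mathcal S(\sigma)$ depends only on $\sigma_{V\setminus(\Lambda+u)}$.
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $r$ from Claim~\ref{claim:local}, and let $G_v$ be the set of vertices within distance $r+1$ of $v$ in $G$. Consider the operators on $(\C^q)^{\otimes V}$ that act only on the registers in $G_v$ and that, together with their adjoints, preserve $\C^\Omega$. Let $\Alg_v$ consist of their restrictions to $\C^\Omega$. Then $Q_v\in\Alg_v$. Join two vertices in $\Gamma$ if their distance in $G$ is at most $2r+2$. This defines a local system of degree $D=\Delta^{2r+3}$, and it is $C_{\mathrm{KPF}}^{-1}$-gapped by Corollary~\ref{cor:gap}.

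We next construct annihilators for a pair $(\Lambda,u)$. For $a\in\mathcal S(\sigma)$, let $g_a(\sigma)$ be the conditional expectation of $g$ given that $V\setminus N$ is pinned to $\sigma_{V\setminus N}$ and $u$ is pinned to $a$. With $a_0=\min\mathcal S(\sigma)$, define
\[
(K_ag)(\sigma)=\sqrt{b/q}\,\big(g_a(\sigma)-g_{a_0}(\sigma)\big)\quad\text{if }a\in\mathcal S(\sigma),\qquad(K_ag)(\sigma)=0\quad\text{otherwise}.
\]

To see that $K_a\in\Alg_u$, fix the spins in $G_u\setminus N$. Let $\pi$ be the resulting Gibbs distribution on $N$, let $p_a=\pi(\sigma_u=a)$, and let $\pi_a=\pi(\cdot\mid\sigma_u=a)$. For $p_a>0$, the operator $K_a$ acts on the registers in $N$ as
\begin{equation}\label{eq:gate}
\sqrt{b/q}\;\ket\pi\Big(p_a^{-1/2}\bra{\pi_a}-p_{a_0}^{-1/2}\bra{\pi_{a_0}}\Big).
\end{equation}
This operator and its adjoint involve only configurations in the support of $\pi$, so they preserve feasibility. If $\pi$ is undefined, or if some $p_a$ lies in $(0,b)$, then the fixed spins do not occur in any feasible configuration, and we set all the operators to zero for that choice.

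For complex numbers $z_a$ indexed by at most $q$ spins, $\sum_a|z_a-z_{a_0}|^2\le\sum_{a<a'}|z_a-z_{a'}|^2\le q\sum_a|z_a|^2$. Also, $p_a\ge b$ and Jensen's inequality give $b\sum_a|g_a|^2\le\E_\pi|g|^2$. Hence $\sum_aK_a^*K_a\le I$, and this holds on all of $(\C^q)^{\otimes V}$.

If $g\in\Ker_N$, then all the $g_a$ coincide. Since $N\subseteq(\Lambda+u)\cap B_1(u)$, this gives (A1). If $g\in\Ker_\Lambda$, then $g(\sigma)=\tilde g(\tau,\sigma_u)$ for some function $\tilde g$, where $\tau=\sigma_{V\setminus(\Lambda+u)}$. Thus $g_a(\sigma)=\tilde g(\tau,a)$. By Claim~\ref{claim:local}, both $K_ag$ and $g_{a_0}$ are functions of $\tau$. This gives (A2). Since $\sigma_u\in\mathcal S(\sigma)$, it also gives
\[
\|Q_ug\|^2\le\|g-g_{a_0}\|^2\le\frac qb\sum_a\|K_ag\|^2,
\]
which is (A3).

Theorem~\ref{thm:general} therefore applies with $\alpha=\min\{C_{\mathrm{KPF}}^{-1},b/q\}$. We have $\Pi_V=\ket\mu\bra\mu$ and $H\le nI$. For either dynamics,
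\[
1-\bra\mu\rho_t\ket\mu\le\alpha^{-1}\tr(\rho_tH)\le C\alpha^{-1}n\,e^{-t/C},
\]
and \eqref{eq:main} follows from \eqref{eq:fid} after enlarging $C$.

It remains to write $\Phi_s$ as a circuit. The update at $v$ is a channel on the connected set $G_v$, which has bounded size. It can be realized by a unitary on these registers and an ancilla of dimension $q+1$ at $v$, followed by a reset of the ancilla. Such a unitary is a product of boundedly many gates on vertices and edges of $G_v$. The updates in each of the $D+1$ layers of $\Phi_s$ act on disjoint sets and run in parallel. So $\Phi_s$ has bounded depth.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:local}]
We use Lemma~\ref{lem:scan} for a smaller local system, which does not involve $r$. Take $\Gamma=G$ and $D=\Delta$, and let $\Alg_v$ be generated by $Q_v$ and the multiplications by functions of $\sigma_v$. This system is $C_{\mathrm{KPF}}^{-1}$-gapped. With its value of $\theta$, choose $m\ge1$ such that $\theta^m<b^2$, and let $r=2(\Delta+1)m+2$.

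By total connectivity, it suffices to show that $\mathcal S(\sigma)=\mathcal S(\sigma')$ when $\sigma,\sigma'\in\Omega$ differ only at a vertex $w\in\Lambda+u$. This is clear if $w\in N$, so assume $\mathrm{dist}_G(u,w)>r$. Suppose that $a\in\mathcal S(\sigma')\setminus\mathcal S(\sigma)$.

Let $S=N+w$. Let $g\in\Ker_S$ be the indicator, normalized in $L^2(\mu)$, of the configurations that agree with $\sigma$ outside $S$. Let $O$ be multiplication by the indicator that $u$ has spin $a$, and let $O'$ be multiplication by the indicator that $w$ has spin $\sigma_w$. Given the spins outside $S$, these two events are disjoint, and each has positive probability. Hence $\av{O'g,Og}=0$ and $\av{O'g,\Pi_SOg}\ge b^2$. But parts (c) and (a) of Lemma~\ref{lem:scan} give
\[
|\av{O'g,(I-\Pi_S)Og}|=|\av{O'g,(T_S^m-\Pi_S)Og}|\le\theta^m<b^2,
\]
a contradiction.
\end{proof}

\subsection{Proof of the lower bound: Lemma~\ref{lem:lb}}

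\begin{proof}[Proof of Lemma~\ref{lem:lb}]
Write the spins as $\pm1$, and let $\ell=\lfloor c\log n\rfloor$ for a small $c=c(\Delta,\beta)>0$. Greedily choose $J\ge n/\Delta^{3\ell+1}$ vertices $u_1,\dots,u_J$ at mutual distance greater than $3\ell$. Since $G$ is connected, there is a vertex $w_j$ at distance exactly $\ell$ from each $u_j$. By Griffiths' inequality,
\[
\E_\mu[\sigma_{u_j}\sigma_{w_j}]\ge z:=\tanh(\beta/2)^\ell .
\]
We take $c$ so small that $Jz^2\to\infty$.

Suppose that the circuit has depth less than $\ell/2$, and let $\nu$ be the law of its measured output. The $2J$ chosen vertices have disjoint backward light cones, so their spins are independent under $\nu$. Denote their means by $m_v$. If $\sum_vm_v^2\ge Jz$, let $f=\sum_vm_v\sigma_v$. Its means under $\mu$ and $\nu$ differ by $\sum_vm_v^2$, and both of its variances are $O(\sum_vm_v^2)$. Otherwise let $f=\sum_j\sigma_{u_j}\sigma_{w_j}$. Then $\E_\nu f\le Jz/2$ and $\E_\mu f\ge Jz$, and both variances are $O(J)$. The variance bounds under $\mu$ follow from Corollary~\ref{cor:gap} with $S=V$, which applies because $\mu$ is spectrally independent \cite{CLV20}.

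In both cases Chebyshev's inequality gives $\|\mu-\nu\|_{TV}\to1$. Measurement does not increase trace distance, so the lemma follows.
\end{proof}

\subsection{Applications of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Corollary~\ref{cor:models}]
For fixed parameters and fixed $\Delta$, each of these models is totally-connected and marginally bounded. For colorings this uses $q\ge\Delta+2$. A feasible configuration can be found greedily. Spectral independence with $\eta=O(1)$ is proved in \cite{ALO20,CLV20} for the first two items, and in \cite{BCC22,Liu21} for the third.

For boxes of $\mathbb Z^d$, the covariance of the spins $\sigma_u,\sigma_v\in\{\pm1\}$ under any pinning is nonnegative, and by \cite{DSS23} it is at most $\E_\mu[\sigma_u\sigma_v]$. The sum of the latter over $v$ is bounded uniformly in the box when $\beta<\beta_c(d)$ \cite{ABF87}. Since the marginals are bounded below, the absolute row sums of $\Psi^\tau$ are bounded. In all cases the conclusion follows from Theorem~\ref{thm:main}.
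\end{proof}

\begin{remark}
One further layer of controlled additions turns $\ket\mu$ into $\sum_\sigma\sqrt{\mu(\sigma)}\ket\sigma\ket\sigma$. Theorem~\ref{thm:main} and Corollary~\ref{cor:models} therefore give the same depth for the purified Gibbs state, also called the thermofield double.
\end{remark}

\section{Injective PEPS on general graphs}

In this section we verify Definition~\ref{def:hyp} for parent Hamiltonians. Here the annihilators do not depend on $\Lambda$.

\begin{proof}[Proof of Theorem~\ref{thm:peps}]
Let $\Ind=E$, let $\Gamma$ be the line graph of $G$, and let $\Alg_e$ consist of all operators on the two endpoints of $e$. This is a local system of degree $2\Delta$, and it is gapped by assumption. Since $A=\bigotimes_xA_x$ is invertible, $\Ker_S$ consists of the vectors $A(\bigotimes_{e\in S}\omega_e\otimes f)$. In particular, $\Ker_E$ is spanned by $\ket\psi$.

Fix $e=\{x,y\}$ and put $A_e=A_xA_y$, so that $\|A_e\|\|A_e^{-1}\|\le\kappa^2$. Let $(\phi_a)_a$ be an orthonormal basis of the orthogonal complement of $\omega_e$ in $\C^\chi\otimes\C^\chi$. Define
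\[
K_a=\kappa^{-2}A_e\ket{\omega_e}\bra{\phi_a}A_e^{-1}=\kappa^{-2}A\ket{\omega_e}\bra{\phi_a}A^{-1}.
\]
The first expression shows that $K_a\in\Alg_e$, and the second gives (A1) and (A2).

For a vector $g$, let $f=(I-\ket{\omega_e}\bra{\omega_e})A_e^{-1}g$. Then
\[
\kappa^{-4}\|A_e^{-1}\|^{-2}\|f\|^2\le\sum_a\|K_ag\|^2\le\kappa^{-4}\|A_e\|^2\|f\|^2\le\|g\|^2 .
\]
Moreover, $g-A_ef$ lies in the kernel of $Q_e$, so $\|Q_eg\|\le\|A_e\|\|f\|$. Thus (A3) holds with constant $\kappa^{-8}$.

We apply Theorem~\ref{thm:general} with $\min\{\alpha,\kappa^{-8}\}$ in place of $\alpha$. The bound on the trace distance follows from $H\le\Delta nI$, the gap and \eqref{eq:fid}, as in the proof of Theorem~\ref{thm:main}. Each layer of $\Phi_s$ consists of channels on the edges of a matching, so $\Phi_s$ is a $G$-local circuit of depth $2\Delta+1$.
\end{proof}

\begin{thebibliography}{MSWC24}
\small

\bibitem[AALV09]{AALV09}
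D.~Aharonov, I.~Arad, Z.~Landau, and U.~Vazirani.
The detectability lemma and quantum gap amplification. In \emph{STOC}, 2009.

\bibitem[AAV16]{AAV16}
A.~Anshu, I.~Arad, and T.~Vidick.
Simple proof of the detectability lemma and spectral gap amplification. \emph{Phys. Rev. B}, 93:205142, 2016.

\bibitem[AAVL11]{AAVL11}
D.~Aharonov, I.~Arad, U.~Vazirani, and Z.~Landau.
The detectability lemma and its applications to quantum Hamiltonian complexity. \emph{New J. Phys.}, 13:113043, 2011.

\bibitem[ABF87]{ABF87}
M.~Aizenman, D.~J. Barsky, and R.~Fern\'andez.
The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.}, 47:343--374, 1987.

\bibitem[ALO20]{ALO20}
N.~Anari, K.~Liu, and S.~Oveis Gharan.
Spectral independence in high-dimensional expanders and applications to the hardcore model. In \emph{FOCS}, 2020.

\bibitem[AT03]{AT03}
D.~Aharonov and A.~Ta-Shma.
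Adiabatic quantum state generation and statistical zero knowledge. In \emph{STOC}, 2003.

\bibitem[BCC$^+$22]{BCC22}
A.~Blanca, P.~Caputo, Z.~Chen, D.~Parisi, D.~\v{S}tefankovi\v{c}, and E.~Vigoda.
On mixing of Markov chains: coupling, spectral independence, and entropy factorization. \emph{Electron. J. Probab.}, 27:1--42, 2022.

\bibitem[BZ23]{BZ23}
A.~Blanca and X.~Zhang.
Rapid mixing of global Markov chains via spectral independence: the unbounded degree case. In \emph{APPROX/RANDOM}, 2023. Theorem numbers refer to the arXiv version.

\bibitem[CLV20]{CLV20}
Z.~Chen, K.~Liu, and E.~Vigoda.
Rapid mixing of Glauber dynamics up to uniqueness via contraction. In \emph{FOCS}, 2020.

\bibitem[CLV21]{CLV21}
Z.~Chen, K.~Liu, and E.~Vigoda.
Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. In \emph{STOC}, 2021.

\bibitem[DSS23]{DSS23}
J.~Ding, J.~Song, and R.~Sun.
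A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Relat. Fields}, 186:477--492, 2023.

\bibitem[FLTZ26]{FLTZ26}
D.~Fang, J.~Lu, Y.~Tong, and C.~Zhao.
Quantum Gibbs sampling through the detectability lemma. arXiv:2604.07214, 2026.

\bibitem[FSY17]{FSY17}
W.~Feng, Y.~Sun, and Y.~Yin.
What can be sampled locally? In \emph{PODC}, 2017.

\bibitem[GMC16]{GMC16}
Y.~Ge, A.~Moln\'ar, and J.~I. Cirac.
Rapid adiabatic preparation of injective projected entangled pair states and Gibbs states. \emph{Phys. Rev. Lett.}, 116:080503, 2016.

\bibitem[GS17]{GS17}
A.~Gily\'en and O.~Sattath.
On preparing ground states of gapped Hamiltonians: an efficient quantum Lov\'asz local lemma. In \emph{FOCS}, 2017.

\bibitem[HW20]{HW20}
A.~W. Harrow and A.~Y. Wei.
Adaptive quantum simulated annealing for Bayesian inference and estimating partition functions. In \emph{SODA}, 2020.

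\bibitem[KBD$^+$08]{KBD08}
B.~Kraus, H.~P. B\"uchler, S.~Diehl, A.~Kantian, A.~Micheli, and P.~Zoller.
Preparation of entangled states by quantum Markov processes. \emph{Phys. Rev. A}, 78:042307, 2008.

\bibitem[KKO86]{KKO86}
P.~Kokotovi\'c, H.~K. Khalil, and J.~O'Reilly.
\emph{Singular Perturbation Methods in Control: Analysis and Design}. Academic Press, 1986.

\bibitem[LDCL25]{LDCL25}
J.~Leng, Z.~Ding, Z.~Chen, and L.~Lin.
Operator-level quantum acceleration of non-logconcave sampling. arXiv preprint, 2025.

\bibitem[Liu21]{Liu21}
K.~Liu.
From coupling to spectral independence and blackbox comparison with the down-up walk. In \emph{APPROX/RANDOM}, 2021.

\bibitem[MSWC24]{MSWC24}
D.~Malz, G.~Styliaris, Z.-Y. Wei, and J.~I. Cirac.
Preparation of matrix product states with log-depth quantum circuits. \emph{Phys. Rev. Lett.}, 132:040404, 2024.

\bibitem[SBBK08]{SBBK08}
R.~D. Somma, S.~Boixo, H.~Barnum, and E.~Knill.
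Quantum simulations of classical annealing processes. \emph{Phys. Rev. Lett.}, 101:130504, 2008.

\bibitem[Sly10]{Sly10}
A.~Sly.
Computational transition at the uniqueness threshold. In \emph{FOCS}, 2010.

\bibitem[SS14]{SS14}
A.~Sly and N.~Sun.
Counting in two-spin models on $d$-regular graphs. \emph{Ann. Probab.}, 42:2383--2416, 2014.

\bibitem[STV12]{STV12}
M.~Schwarz, K.~Temme, and F.~Verstraete.
Preparing projected entangled pair states on a quantum computer. \emph{Phys. Rev. Lett.}, 108:110502, 2012.

\bibitem[TW25]{TW25}
K.~Temme and P.~Wocjan.
Quantized Markov chain couplings that prepare qsamples. arXiv preprint, 2025.

\bibitem[VWC09]{VWC09}
F.~Verstraete, M.~M. Wolf, and J.~I. Cirac.
Quantum computation and quantum-state engineering driven by dissipation. \emph{Nature Physics}, 5:633--636, 2009.

\bibitem[VWPC06]{VWPC06}
F.~Verstraete, M.~M. Wolf, D.~P\'erez-Garc\'ia, and J.~I. Cirac.
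Criticality, the area law, and the computational power of projected entangled pair states. \emph{Phys. Rev. Lett.}, 96:220601, 2006.

\bibitem[WA08]{WA08}
P.~Wocjan and A.~Abeyesinghe.
Speedup via quantum sampling. \emph{Phys. Rev. A}, 78:042336, 2008.

\bibitem[ZC14]{ZC14}
P.~Zanardi and L.~Campos Venuti.
Coherent quantum dynamics in steady-state manifolds of strongly dissipative systems. \emph{Phys. Rev. Lett.}, 113:240406, 2014.

\bibitem[Zha26]{Zha26}
N.~Zhao.
Ancilla-efficient QSAMPLE preparation for reversible Markov chains. arXiv:2605.23442, 2026.

\end{thebibliography}

\end{document}
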